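\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Kac}{K^{\mathrm{ac}}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
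\DeclareMathOperator{\ind}{ind}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Greenberg's generalized conjecture in $p$-extensions]
{Elliptic units at supersingular primes and Greenberg's generalized conjecture in $p$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be an imaginary quadratic field and $p \geq 5$ a prime which neither splits in $K$ nor divides its class number.
We prove Greenberg's generalized conjecture for every $p$-extension of $K$, abelian or not, which is unramified outside $p$ and one non-split prime.
Over suitable CM fields we prove it with arbitrarily many ramified primes.
The main input is a theorem of Ferrero--Washington type for the reductions of elliptic units at a supersingular prime.
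\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In two-variable Iwasawa theory over an imaginary quadratic field, the modules in which one $p$-adic prime may ramify are well understood.
Rubin \cite{Rub91} determined their characteristic ideals, and Johnson-Leung--Kings \cite{JK11} proved an equivariant main conjecture.
Kataoka \cite{Kat20} then expressed the Fitting ideals of the $S$-ramified modules by $p$-adic $L$-functions, when $p$ splits and $S$ contains exactly one prime above $p$.

Much less is known when $S$ contains no prime above $p$, although this case includes the limit of the ideal class groups.
Greenberg's generalized conjecture \cite[Conjecture 3.5]{Gre01} predicts that this limit, taken over the compositum of all $\Z_p$-extensions of a number field, is pseudo-null.
Such pseudo-nullity is the standing hypothesis of Iwasawa theory in codimension two \cite{BCG20}.
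Minardi \cite{Min86} proved the conjecture for imaginary quadratic fields of class number prime to $p$.
Itoh \cite{Ito11} and Fujii \cite{Fuj17} extended his result to certain CM fields in which $p$ splits completely, again with class number prime to $p$.
McCallum \cite{McC01} and Sharifi \cite{Sha08} gave criteria for $\Q(\mu_p)$ which can be checked one prime at a time.

A basic difficulty is that the conjecture is not known to pass to $p$-extensions, in contrast with the vanishing of the cyclotomic $\mu$-invariant \cite{Iwa73}.
Kleine \cite{Kle16} obtained results of this kind for extensions unramified outside $p$.
In this paper we allow tame ramification.
We prove the conjecture for all number fields inside certain large pro-$p$ extensions, with a hypothesis on the base field only.

Let us set up the notation.
Throughout, $p \geq 5$ is a prime and $K \subset \C$ is an imaginary quadratic field.
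We write $K_{\infty}$ for the $\Z_p^2$-extension of $K$, and $\Kac = \bigcup_n K_n$ for the anticyclotomic $\Z_p$-extension with its layers.
For a number field $F$, let $h_F$ be its class number and $\wt{F}$ the compositum of its $\Z_p$-extensions.
If $F \supset K$, we put $F_{\infty} = F K_{\infty}$.
A \emph{$p$-extension} of $F$ is a finite extension whose Galois closure over $F$ has $p$-power degree.
For an algebraic extension $\FF$ of $\Q$, let $X(\FF)$ be the Galois group of its maximal unramified abelian pro-$p$ extension.
We say that \emph{GGC holds for $F$} if $X(\wt{F})$ is pseudo-null over $\Z_p[[\Gal(\wt{F}/F)]]$.

\subsection{One tamely ramified prime}

Our first result concerns the base field $K$.

\begin{thm}\label{thm:one}
Suppose that $X(K_{\infty})$ is finitely generated over $\Z_p$.
Let $\ell \neq p$ be any prime which does not split in $K$, and let $L$ be any $p$-extension of $K$ which is unramified outside $p\ell$.
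Then $X(L_{\infty})$ is finitely generated over $\Z_p$, and GGC holds for $L$.
\end{thm}

The hypothesis holds if $p$ does not split in $K$ and $p \nmid h_K$.
It also holds if $p$ splits and the cyclotomic $\lambda$-invariant of $K$ is $1$ (Lemma \ref{lem:vanish}).
The modules $X(L_{\infty})$ in the theorem can have arbitrarily large $\Z_p$-rank, and their finite generation fails once two non-split primes are allowed (Remark \ref{rem:sharp}).

\begin{rem}
The one-variable analogue of Theorem \ref{thm:one} would be Greenberg's conjecture \cite{Gre76} for the $p$-extensions of $\Q$ unramified outside $p\ell$.
As far as we know, this is open for general $\ell$ even for the subfield of degree $p$ of $\Q(\mu_{\ell})$.
What helps in two variables is that $\ell$ splits completely in $\Kac/K$, so that equidistribution can be used.
\end{rem}

\subsection{Arbitrarily many tamely ramified primes}

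Over a larger base field, the bound on the number of ramified primes disappears.
Let $M$ be a CM field of degree at least $4$ which is Galois over $\Q$, and put $F = MK$.
Among the primes $\ell \neq p$ which split completely in $M$, let
\begin{itemize}
\item $\PP$ be the set of those which do not split in $K$;
\item $\PP'$ be the set of those for which some unit of $F$ is not a $p$-th power modulo some prime of $F$ above $\ell$.
\end{itemize}

\begin{thm}\label{thm:many}
The following are true.

(1) If $X(F_{\infty})$ is finitely generated over $\Z_p$, then GGC holds for every $p$-extension of $F$ unramified outside $\{p\} \cup \PP$.

(2) If $F$ has only one prime above $p$ and $p \nmid h_F$, then GGC holds for every $p$-extension of $F$ unramified outside $\{p\} \cup \PP \cup \PP'$.
\end{thm}

For $M = \Q(\mu_p)$ we obtain the following.

\begin{cor}\label{cor:cyc}
Suppose that $p$ is inert in $K$ and does not divide the class number of $K(\mu_p)$.
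Let $k$ be a $p$-extension of $\Q$ such that no prime ramified in $k$ splits completely in $K(\mu_{p^2})$.
Then GGC holds for $kK(\mu_p)$.
\end{cor}

For instance, GGC holds at $p=5$ for $k(\mu_{15})$, where $k$ is any $5$-extension of $\Q$ unramified at the primes $\ell \equiv 1 \pmod{75}$.
The corollary applies equally to $\Q(\mu_{28})$ with $p = 7$ and to $\Q(\mu_{33})$ and $\Q(\mu_{44})$ with $p = 11$, since these four fields have class number one \cite[Theorem 11.1]{Was97}.
Remark \ref{rem:examples} gives a field $F$ as in Theorem \ref{thm:many}(2) for every $p \equiv 3 \pmod 4$.

\subsection{Units at supersingular primes}

Both theorems rest on the following result, which needs no hypothesis on $h_K$ or on the decomposition of $p$.

\begin{thm}\label{thm:units}
Let $\ell \neq p$ be a prime which does not split in $K$, and let $\fl$ be the prime of $K$ above $\ell$.
Then the cokernel of
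\[
\OO_{K_n}^{\times} \to (\OO_{K_n}/\fl \OO_{K_n})^{\times} \otimes \F_p
\]
has bounded order as $n \to \infty$.
\end{thm}

If $N\fl \equiv 1 \pmod p$, the target has dimension $p^n$ and the unit rank is $p^n - 1$, so there are barely enough units.
The theorem implies that allowing ramification at $\fl$ does not change the $\mu$-invariant of $\Kac/K$ from zero to nonzero.
We view it as a tame counterpart of the Ferrero--Washington theorem \cite{FW79}.
Tamely ramified Iwasawa modules over $K$ were studied earlier by Itoh--Takakura \cite{IT14} and Kataoka \cite{Kat17}.

We sketch the proofs.
The reductions of elliptic units at $\fl$ define a function on the Bruhat--Tits tree of $\SL_2(\Q_p)$.
It is a finite sum of functions invariant under cocompact lattices, and we separate the summands by Ratner's theorem.
This is the method that Vatsal \cite{Vat02} and Cornut \cite{Cor02} introduced for Heegner points.
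A single summand is nonzero because of a Hecke relation for the discrete logarithm of the discriminant on supersingular curves.
That relation is the one satisfied by the higher Eisenstein element of Lecouturier \cite{Lec21}, whose connection with elliptic units is used in \cite{DHRV22}.

To reach GGC, we work with pseudo-nullity \emph{modulo $p$} of tamely ramified modules.
This property does pass to $p$-extensions.
It can fail only along the divisors cut out by the Frobenius elements of the tame primes.
For a non-split prime the divisor contains the anticyclotomic line, on which Theorem \ref{thm:units} excludes the failure.
When there are several primes, the $p$-adic six exponentials theorem shows that their divisors are distinct.
The use of transcendence to compare Frobenius elements in $\Z_p$-extensions appears already in \cite{Ems87}.

\begin{rem}
We do not prove GGC for all $p$-extensions of these base fields.
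In particular, we have no analogue of Theorem \ref{thm:units} for a prime split in $K$.
Such a prime splits completely in a $\Z_p$-extension other than $\Kac$, where the argument with Ratner's theorem is not available.
Independence statements of this type are difficult in other directions; for the cyclotomic direction, see the conjectures of He--Yan \cite{HY26}.
\end{rem}

\subsection{Outline of this paper}

Section \ref{sec:prelim} introduces tamely ramified modules and a strong form of pseudo-nullity.
Section \ref{sec:tame} studies how that property behaves when the field or the ramification set grows.
Section \ref{sec:ss} proves a non-vanishing result on supersingular curves, from which Section \ref{sec:units} derives Theorem \ref{thm:units}.
Theorems \ref{thm:one} and \ref{thm:many} are proved in Section \ref{sec:GGC}.
Section \ref{sec:app} gives applications to $\Z_p$-extensions and to fine Selmer groups.

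\section{Definitions and preliminaries}\label{sec:prelim}

For a pro-$p$ group $H$, we put $\Lambda(H) = \Z_p[[H]]$ and $\Omega(H) = \F_p[[H]]$.

\subsection{Tamely ramified Iwasawa modules}

Let $F$ be a number field and $S_p$ its set of $p$-adic primes.
The letter $T$ always denotes a finite set of finite primes of $F$ disjoint from $S_p$.
We use the same letters for the sets of primes above them in extensions of $F$.

\begin{defn}
For an algebraic extension $\FF/F$, let $X_T(\FF)$ be the Galois group of the maximal abelian pro-$p$ extension of $\FF$ unramified outside $T$.
\end{defn}

Thus $X(\FF) = X_{\emptyset}(\FF)$ is a quotient of $X_T(\FF)$.
The following control lemma is standard.

\begin{lem}\label{lem:control}
Let $\FF/F$ be an algebraic extension with finitely many primes above $p$.
Let $\LL/\FF$ be a Galois extension, unramified outside $T \cup S_p$, whose group $H$ is a pro-$p$ $p$-adic Lie group (possibly finite).
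Then $X_T(\LL)$ is finitely generated over $\Lambda(H)$ if and only if $X_T(\FF)$ is finitely generated over $\Z_p$.
\end{lem}

\begin{proof}
Let $\MM/\LL$ be the extension with group $X_T(\LL)_H$, and put $J = \Gal(\MM/\FF)$.
In the exact sequence
\[
H_2(H, \Z_p) \to X_T(\LL)_H \to J^{\mathrm{ab}} \to H^{\mathrm{ab}} \to 0,
\]
the groups $H_2(H, \Z_p)$ and $H^{\mathrm{ab}}$ are finitely generated over $\Z_p$.
The field $\MM$ contains the extension of $\FF$ with group $X_T(\FF)$, and $\MM/\FF$ is unramified outside $T \cup S_p$.
Hence $X_T(\FF)$ is the quotient of $J^{\mathrm{ab}}$ by the inertia groups of the finitely many $p$-adic primes of $\FF$.
An inertia group of $J$ above $p$ injects into $H$, so it is topologically finitely generated.
Therefore $X_T(\LL)_H$ is finitely generated over $\Z_p$ if and only if $X_T(\FF)$ is.
We conclude by Nakayama's lemma.
\end{proof}

Taking $\FF = F$, we see that $X_T(\wt{F})$ is finitely generated over $\Lambda(\Gal(\wt{F}/F))$.
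We will also use the well-known fact that $K_{\infty}$, and hence $F_{\infty}$ for $F \supset K$, has only finitely many primes above $p$.

\begin{lem}\label{lem:vanish}
(1) If $F$ has only one prime above $p$ and $X_T(F) = 0$, then $X_T(\FF) = 0$ for every field $\FF$ between $F$ and $\wt{F}$.

(2) If $p$ splits in $K$ and the cyclotomic $\lambda$-invariant of $K$ is $1$, then $X(K_{\infty}) = 0$.
\end{lem}

\begin{proof}
(1) Let $\MM/\FF$ be the extension with group $X_T(\FF)$, and let $I \subset \Gal(\MM/F)$ be an inertia group above $p$.
By assumption, $I$ surjects onto the abelianization of the pro-$p$ group $\Gal(\MM/F)$, so it is the whole group.
On the other hand, $I \cap X_T(\FF) = 1$.

(2) Let $K^{\mathrm{cyc}}$ be the cyclotomic $\Z_p$-extension of $K$.
The group $X(K^{\mathrm{cyc}})$ is free of rank $\lambda = 1$ over $\Z_p$, by \cite{FW79} and \cite[Corollary 13.29]{Was97}.
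Hence the maximal unramified pro-$p$ extension of $K^{\mathrm{cyc}}$ has group $\Z_p$.
It contains $K_{\infty}$ since $p$ splits, so it equals $K_{\infty}$.
\end{proof}

\subsection{Small modules}

Let $\Gamma \simeq \Z_p^d$ with $d \geq 2$.

\begin{defn}
A finitely generated $\Lambda(\Gamma)$-module $Y$ is \emph{small} if $Y/pY$ is pseudo-null over $\Omega(\Gamma)$.
This means that the support of $Y/pY$ contains no prime of $\Omega(\Gamma)$ of height at most one, or equivalently that $\dim (Y/pY) \leq d-2$.
\end{defn}

A small module has dimension at most $d-1$, so it is pseudo-null over $\Lambda(\Gamma)$.
If $d = 2$, the small modules are exactly those which are finitely generated over $\Z_p$.
The next lemma follows an argument of Greenberg \cite{Gre78}.

\begin{lem}\label{lem:noether}
A finitely generated $\Lambda(\Gamma)$-module $Y$ is small if and only if it is finitely generated over $\Lambda(H)$ for some closed subgroup $H$ with $\Gamma/H \simeq \Z_p^2$.
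\end{lem}

\begin{proof}
By Nakayama's lemma we may assume $pY = 0$.
If $Y$ is finitely generated over $\Omega(H)$ for a closed subgroup $H$, then its dimensions over $\Omega(H)$ and over $\Omega(\Gamma)$ agree.
This proves the ``if'' part.

Conversely, let $Y$ be small and finitely generated over $\Omega(H)$, where $H$ is a direct summand of $\Gamma$ of rank $e > d-2$.
Then $Y$ is killed by some nonzero $f \in \Omega(H)$.
We claim that $f$ has nonzero image in $\Omega(H/H')$ for some $H'$ with $H/H' \simeq \Z_p$.
This is trivial if $e = 1$.
If $e \geq 2$, the elements $\sigma - 1$ with $\sigma \in H \setminus H^p$ generate infinitely many distinct primes of height one.
One of them does not contain $f$, so we may pass to $H/\sigma^{\Z_p}$ and use induction.

For such an $H'$, the module $Y_{H'}$ is finite, so $Y$ is finitely generated over $\Omega(H')$.
Starting from $H = \Gamma$ and applying this twice, we obtain the lemma.
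\end{proof}

\section{Small modules and tame ramification}\label{sec:tame}

In this section, $F$ is a finite extension of $K$ and $\Gamma = \Gal(\wt{F}/F)$.

\subsection{Passing to $p$-extensions}

Deducing pseudo-nullity from a smaller multiple $\Z_p$-extension is a familiar device (see \cite{Min86}, \cite{Ban07}, \cite{Kle16}).
For smallness it works in both directions.

\begin{prop}\label{prop:ascent}
The following are equivalent.
\begin{itemize}
\item[(i)] $X_T(\wt{F})$ is small.
\item[(ii)] There is a $\Z_p^2$-extension $N/F$ with finitely many primes above $p$ such that $X_T(N)$ is finitely generated over $\Z_p$.
\end{itemize}
Suppose that they hold, and let $L/F$ be a $p$-extension unramified outside $T \cup S_p$.
Then $X_T(LN)$ is finitely generated over $\Z_p$, and GGC holds for $L$.
\end{prop}

\begin{proof}
Lemmas \ref{lem:control} and \ref{lem:noether} show that (ii) implies (i).
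Assume (i).
The decomposition group $D_{\fp} \subset \Gamma$ of each $\fp \in S_p$ has rank at least two, because its image in $\Gal(F_{\infty}/F)$ is open.
Hence
\[
X_T(\wt{F}) \oplus \bigoplus_{\fp \in S_p} \Lambda(\Gamma/D_{\fp})
\]
is small.
Take $H$ for this module as in Lemma \ref{lem:noether}, and let $N$ be its fixed field.
Each $\Gamma/HD_{\fp}$ is finite, so $N$ has finitely many primes above $p$.
Now Lemma \ref{lem:control} gives (ii).

The extension $LN/N$ is a tower of cyclic extensions of degree $p$ unramified outside $T \cup S_p$.
Applying Lemma \ref{lem:control} at each step, we see that $X_T(LN)$ is finitely generated over $\Z_p$.
Thus (ii) holds for $L$.
Therefore $X_T(\wt{L})$ is small, and its quotient $X(\wt{L})$ is pseudo-null.
\end{proof}

\subsection{Frobenius divisors}

Let $v \nmid p$ be a finite prime of $F$ and $\phi_v \in \Gamma$ its Frobenius element.
It is nontrivial, since $v$ does not split completely in the cyclotomic $\Z_p$-extension.
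Write $\phi_v = \gamma_v^{p^a}$ with $\gamma_v \in \Gamma \setminus \Gamma^p$, and put
\[
\fq_v = (\gamma_v - 1) \subset \Omega(\Gamma).
\]
This is a prime of height one.
As $\phi_v - 1 = (\gamma_v - 1)^{p^a}$ in $\Omega(\Gamma)$, it is the only prime of height at most one which contains $\phi_v - 1$.
We have $\fq_v = \fq_{v'}$ if and only if $\phi_v$ and $\phi_{v'}$ are proportional in $\Gamma \otimes_{\Z_p} \Q_p$.

\begin{lem}\label{lem:inertia}
For $v \notin T$, the kernel of the surjection
\[
X_{T \cup \{v\}}(\wt{F})/p \to X_T(\wt{F})/p
\]
is killed by $\phi_v - 1$.
\end{lem}

\begin{proof}
The kernel is topologically generated by the images of the inertia groups at the primes of $\wt{F}$ above $v$.
The ramification is tame, so each image has order at most $p$.
Each image is stable under $\phi_v$, which fixes every prime above $v$.
Since $\phi_v$ lies in a pro-$p$ group, it acts trivially on each image.
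\end{proof}

\begin{prop}\label{prop:oneprime}
Suppose that $X(\wt{F})$ is small.
Let $F'/F$ be a $\Z_p$-extension with finitely many primes above $p$.
If $v$ splits completely in $F'$ and $X_{\{v\}}(F')$ is finitely generated over $\Z_p$, then $X_{\{v\}}(\wt{F})$ is small.
\end{prop}

\begin{proof}
Put $Y = X_{\{v\}}(\wt{F})/p$.
By Lemma \ref{lem:inertia}, it suffices to show that $\fq_v$ is not in the support of $Y$.
Put $H = \Gal(\wt{F}/F')$ and let $I$ be the kernel of $\Omega(\Gamma) \to \Omega(\Gamma/H)$, which is a non-maximal prime ideal.
Since $\phi_v \in H$ and $\Gamma/H$ is torsion-free, we have $\gamma_v \in H$, that is, $\fq_v \subset I$.
If $\fq_v$ were in the support of $Y$, then $I$ would be in the support of $Y/IY$.
But $Y/IY = Y_H$ is finite by Lemma \ref{lem:control}.
\end{proof}

\begin{prop}\label{prop:manyprimes}
Suppose that $T$ is nonempty, that $X_{\{v\}}(\wt{F})$ is small for every $v \in T$, and that the primes $\fq_v$ for $v \in T$ are pairwise distinct.
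Then $X_T(\wt{F})$ is small.
\end{prop}

\begin{proof}
Let $\fq$ be a prime of $\Omega(\Gamma)$ of height at most one.
We can choose $v_0 \in T$ such that $\phi_v - 1 \notin \fq$ for all $v \in T \setminus \{v_0\}$.
By Lemma \ref{lem:inertia}, the map $X_T(\wt{F})/p \to X_{\{v_0\}}(\wt{F})/p$ becomes an isomorphism after localization at $\fq$.
The target vanishes there.
\end{proof}

\section{Supersingular elliptic curves}\label{sec:ss}

In this section, $\ell$ is a prime with $\ell^2 \equiv 1 \pmod p$.
We fix a surjective homomorphism
\[
\ind: \F_{\ell^2}^{\times} \to \F_p.
\]

\subsection{Discriminant quotients}

Consider elliptic curves over an algebraically closed field of characteristic $0$ or $\ell$.
Let $\Delta(A, \omega)$ be the discriminant of a curve $A$ with respect to a nonzero invariant differential $\omega$, so that $\Delta(A, c\omega) = c^{-12}\Delta(A, \omega)$.
For a separable isogeny $\varphi: A \to A'$, put
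\[
u(\varphi) = \frac{\Delta(A', \omega')}{\Delta(A, \varphi^*\omega')}.
\]
This does not depend on $\omega'$.
It is multiplicative in $\varphi$ and equals $1$ on isomorphisms.
If a separable endomorphism $\alpha$ acts on differentials by the scalar $d\alpha$, then
\begin{equation}\label{eq:endo}
u(\alpha) = (d\alpha)^{12}.
\end{equation}
At a prime of good reduction not dividing $\deg \varphi$, the element $u(\varphi)$ is a unit and its formation commutes with reduction.

For an odd prime $q \neq \ell$, we have
\begin{equation}\label{eq:hecke}
\prod_{C} u(A \to A/C) = q^{12},
\end{equation}
where $C$ runs over the $q+1$ subgroups of order $q$.
Over $\C$ this is the classical identity
\[
\Delta(q\tau) \prod_{b=0}^{q-1} \Delta\Big(\frac{\tau+b}{q}\Big) = \Delta(\tau)^{q+1}.
\]
In characteristic $\ell$ it follows by lifting $A$.
If $\varphi: A \to A'$ has degree $p$, then $u(\varphi) u(\widehat{\varphi}) = p^{12}$ for the dual isogeny $\widehat{\varphi}$.
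Hence \eqref{eq:hecke} for $A'$ gives
\begin{equation}\label{eq:dist}
u(\varphi) = \prod_{C \neq \varphi(A[p])} u(A' \to A'/C),
\end{equation}
where $C$ runs over the remaining $p$ subgroups of order $p$ of $A'$.

From now on in this section, all curves are supersingular curves over $\ol{\F}_{\ell}$.
Each of them has a model over $\F_{\ell^2}$ with Frobenius endomorphism $-\ell$.
Isogenies between such models commute with Frobenius, so they are defined over $\F_{\ell^2}$.
Thus $u(\varphi) \in \F_{\ell^2}^{\times}$, and $\ind u(\varphi)$ is defined.

\begin{lem}\label{lem:SA}
(1) Let $n$ be a squarefree integer prime to $\ell$, and let $r \nmid n\ell$ be a prime.
Let $C \subset A$ and $C' \subset A'$ be subgroups of order $n$.
Then there is an isogeny $A \to A'$ which maps $C$ onto $C'$ and whose degree is an even power of $r$.

(2) For $\alpha \in \End(A)$, we have $d\alpha \in \F_{\ell^2}$ and $(d\alpha)^{\ell+1} = \deg \alpha$ in $\F_{\ell}$.
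Every $z \in \F_{\ell^2}$ with $z^{\ell+1} = 1$ is of the form $p^{-j} d\alpha$ with $\deg \alpha = p^{2j}$.
\end{lem}

\begin{proof}
These are standard consequences of Deuring's theory and strong approximation; see \cite[Chapters 28 and 42]{Voi21}.
The algebra $B = \End(A) \otimes \Q$ is the quaternion algebra ramified at $\ell$ and $\infty$.
A superscript $1$ will denote elements of reduced norm one.

(1) Let $R = \End(A, C)$, an Eichler order of level $n$.
The isomorphism classes of pairs $(A', C')$ are parametrized by $B^{\times} \backslash \widehat{B}^{\times} / \widehat{R}^{\times}$.
The reduced norm maps $\widehat{R}^{\times}$ onto $\widehat{\Z}^{\times}$ and $B^{\times}$ onto $\Q_{>0}$.
So strong approximation gives $\widehat{B}^{\times} = B^{\times} B_r^1 \widehat{R}^{\times}$.
An element of $B_r^1$ corresponds to an isogeny whose degree is an even power of $r$.

(2) Let $R = \End(A)$.
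The map $d$ is the reduction of $R_{\ell}$ modulo its maximal ideal, which gives the first assertion.
By Teichm\"uller lifts, $R_{\ell}^1$ surjects onto the elements of norm one in $\F_{\ell^2}$.
Finally, $R[1/p]^1$ is dense in $R_{\ell}^1$ by strong approximation.
\end{proof}

\subsection{A non-vanishing result}

Let $m \geq 1$ be a squarefree integer prime to $p\ell$.
For subgroups $C, P \subset A$ of orders $m$ and $p$ respectively, put
\[
\Phi_m(A, C, P) = \sum_{b \mid m} \ind u\big(A/C[b] \to A/(C[b] + P)\big) \in \F_p.
\]

\begin{prop}\label{prop:nonzero}
The function $\Phi_m$ is not identically zero.
\end{prop}

\begin{proof}
We first reduce to $m = 1$.
Suppose that $\Phi_m = 0$ and $m = m'r$ with $r$ prime.
For an isogeny $\psi: A \to A'$ of degree $r$ and a subgroup $C \subset A$ of order $m'$, we have
\[
0 = \Phi_m(A, C + \ker \psi, P) = \Phi_{m'}(A, C, P) + \Phi_{m'}(A', \psi C, \psi P).
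\]
Thus $\Phi_{m'}$ changes sign under every isogeny of degree $r$.
By Lemma \ref{lem:SA}(1) with $n = m'p$, it is constant.
Since $p$ is odd, it follows that $\Phi_{m'} = 0$.

Now suppose that $\Phi_1 = 0$.
Then $\ind u(\psi) = 0$ for all isogenies $\psi$ of $p$-power degree.
As $p \nmid 12$, formula \eqref{eq:endo} shows that $\ind(d\alpha) = 0$ for all endomorphisms $\alpha$ of $p$-power degree.
In particular $\ind(p) = 0$.
By Lemma \ref{lem:SA}(2), $\ind$ vanishes on the subgroup of order $\ell + 1$.
Its index is $\ell - 1$, so we must have $\ell \equiv 1 \pmod p$.

It follows that $\ind(\deg \alpha) = (\ell + 1) \ind(d\alpha) = 2 \ind(d\alpha)$ for every separable endomorphism $\alpha$, and that $\ind$ is nontrivial on $\F_{\ell}^{\times}$.
Let $\varphi: A \to A'$ be any separable isogeny.
Choose $\psi: A' \to A$ of $p$-power degree, by Lemma \ref{lem:SA}(1).
Then
\[
\ind u(\varphi) = \ind u(\psi\varphi) = 6 \ind(\deg \psi\varphi) = 6 \ind(\deg \varphi).
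\]
Substituting this into \eqref{eq:hecke}, we get $6(q+1)\ind(q) = 12 \ind(q)$.
Hence
\[
(q - 1) \ind(q) = 0
\]
for every odd prime $q \neq \ell$.
By Dirichlet's theorem we can take $q \equiv 2 \pmod p$ which is a primitive root modulo $\ell$.
This is a contradiction.
\end{proof}

\section{Units in the anticyclotomic tower}\label{sec:units}

We now prove Theorem \ref{thm:units}.
There is nothing to prove unless $N\fl \equiv 1 \pmod p$, so we assume this congruence.
Then Section \ref{sec:ss} applies to $\ell$.
If $\ell$ ramifies in $K$, we moreover have $\ell \equiv 1 \pmod p$.

\subsection{Functions on the tree}

Put $V = K \otimes \Q_p$.
An \emph{edge} is a pair of $\Z_p$-lattices $x \subset y$ in $V$ with $[y : x] = p$, up to simultaneous scaling by $\Q_p^{\times}$.
It is the oriented edge from $[x]$ to $[y]$ in the Bruhat--Tits tree.
The \emph{successors} of this edge are the $p$ edges which start at $[y]$ and do not end at $[x]$.
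An $\F_p$-valued function $f$ on edges is \emph{additive} if $f(e) = \sum_{e'} f(e')$ for every $e$, where $e'$ runs over the successors of $e$.

Let $U_e \subset \mathbb{P}(V)$ be the compact open set of ends of the half-lines which begin with $e$.
The additive functions are exactly the functions $e \mapsto \nu(U_e)$ for $\F_p$-valued measures $\nu$ on $\mathbb{P}(V)$.
Indeed, the edges pointing away from a fixed vertex define $\nu$, and any other edge is reduced to these by passing to successors finitely many times.

We need the following consequence of Ratner's theorem \cite{Rat95}.

\begin{thm}[{Vatsal \cite{Vat02}, Cornut \cite[\S 3]{Cor02}}]\label{thm:ratner}
Let $\Pi_1, \dots, \Pi_s$ be discrete cocompact subgroups of $\SL_2(\Q_p)$ which contain $-1$ and are pairwise non-commensurable.
Then the diagonal image of $\SL_2(\Q_p)$ is dense in $\prod_{i=1}^s \Pi_i \backslash \SL_2(\Q_p)$.
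\end{thm}

\begin{cor}\label{cor:indep}
Let $\Pi_1, \dots, \Pi_s \subset \SL(V)$ be as in Theorem \ref{thm:ratner}, and let $f_i$ be a $\Pi_i$-invariant additive function.
If $\sum_i f_i = 0$, then $f_i = 0$ for every $i$.
\end{cor}

\begin{proof}
For a fixed edge $e$, the function $(g_i)_i \mapsto \sum_i f_i(g_i e)$ on $\prod_i \Pi_i \backslash \SL(V)$ is locally constant and vanishes on the diagonal.
Hence it vanishes identically, and each $f_i$ is constant on the $\SL(V)$-orbit of $e$.
The $p$ successors of an edge lie in a single $\SL(V)$-orbit.
Additivity now gives $f_i(e) = p f_i(e') = 0$.
\end{proof}

\subsection{Elliptic units}

Put $\fo = \OO_K[1/p]$.
For a fractional ideal $\fa$ of $\fo$ and a lattice $x \subset V$, the intersection $\fa \cap x$ is a $\Z$-lattice in $K$.
We regard $E_{\fa, x} = \C/(\fa \cap x)$ as an elliptic curve over $\ol{\Q}$; its $p$-adic Tate module is $x$.
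For an edge $e = (x \subset y)$, put
\[
u_{\fa}(e) = u(E_{\fa, x} \to E_{\fa, y}) = \frac{\Delta(\fa \cap y)}{\Delta(\fa \cap x)}.
\]
This is a $p$-unit, since CM curves have potentially good reduction everywhere.

For a finite id\`ele $s$ of $K$, let $[s]$ be its Artin symbol, normalized so that uniformizers correspond to geometric Frobenius elements.
By the main theorem of complex multiplication \cite[Theorem 5.4]{Shi71}, $u_{\fa}(e)$ is abelian over $K$ and
\begin{equation}\label{eq:shimura}
[s] u_{\fa}(e) = u_{s\fa}(s_p e).
\end{equation}
Let $K[p^n]$ be the ring class field of conductor $p^n$ and $K[p^{\infty}]$ the union of these fields.
Then
\[
\GG := \Gal(K[p^{\infty}]/K) = \widehat{K}^{\times} \Big/ K^{\times} \Big( \Z_p^{\times} \times \prod_{r \neq p} (\OO_K \otimes \Z_r)^{\times} \Big),
\]
so all $u_{\fa}(e)$ lie in $K[p^{\infty}]$.
Note that the id\`eles of $\Q$ have trivial image in $\GG$.
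The torsion subgroup $\GG_0$ of $\GG$ is finite, and its fixed field is $\Kac$.

Consider the orders $x_n = \Z_p + p^n (\OO_K \otimes \Z_p)$.
For $n \geq 1$, let $e_n$ be the edge from $[x_{n-1}]$ to $[x_n]$.
Then $u_{\fo}(e_n) \in K[p^n]$.
The group $\Gal(K[p^{n+1}]/K[p^n]) \simeq x_n^{\times}/x_{n+1}^{\times}$ permutes the successors of $e_n$ simply transitively.
By \eqref{eq:dist} and \eqref{eq:shimura}, the elements $u_{\fo}(e_n)$ are therefore norm compatible.

Take $n_0 \geq 1$ such that $\GG_0$ injects into $\Gal(K[p^{n_0}]/K)$.
For $n \geq n_0$, put
\[
\varepsilon_n = \prod_{\sigma \in \GG_0} \sigma u_{\fo}(e_n).
\]
This is the norm of $u_{\fo}(e_n)$ from $K[p^n]$ to $\Kac \cap K[p^n]$.
Hence $(\varepsilon_n)_n$ is a norm compatible system of $p$-units in $\Kac/K$.

\subsection{Reduction at $\ell$}

Fix a prime of $\ol{\Q}$ above $\fl$.
Since $\ell$ does not split in $K$, the reductions $\ol{E}_{\fa, x}$ at this prime are supersingular.
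We apply $\ind$ to algebraic numbers through their reductions, and put
\[
f_{\fa}(e) = \ind u_{\fa}(e) = \ind u(\ol{E}_{\fa, x} \to \ol{E}_{\fa, y}).
\]
By \eqref{eq:dist}, this function is additive.

The identity map of $\C$ induces quasi-isogenies between all the curves $\ol{E}_{\fa, x}$, compatible with the identifications of their rational Tate modules with $V$.
Hence the quaternion algebra
\[
B = \End(\ol{E}_{\fa, x}) \otimes \Q \subset \End_{\Q_p}(V)
\]
does not depend on $\fa$ or $x$.
It contains $K$, and $B \otimes \Q_p = \End_{\Q_p}(V)$.
Let $\Pi_{\fa}$ be the group of elements of reduced norm one in $\End(\ol{E}_{\fa, x})[1/p]$, which does not depend on $x$.
As $B$ is definite, the $\Pi_{\fa}$ are discrete cocompact subgroups of $\SL(V)$.
They contain $-1$ and are all commensurable with $\Pi = \Pi_{\fo}$.

\begin{lem}\label{lem:lattice}
(1) The function $f_{\fa}$ is $\Pi_{\fa}$-invariant.

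(2) For $t, t' \in V^{\times}$, the groups $t^{-1}\Pi t$ and $t'^{-1} \Pi t'$ are commensurable if and only if $t/t' \in K^{\times}\Q_p^{\times}$.
\end{lem}

\begin{proof}
(1) An element $g \in \Pi_{\fa}$ induces isomorphisms $\ol{E}_{\fa, x} \simeq \ol{E}_{\fa, gx}$ for all $x$.
They are compatible with the isogenies given by inclusions of lattices.

(2) We may assume $t' = 1$.
The ``if'' part is clear, since $K^{\times} \subset B^{\times}$.
Conversely, every subgroup of finite index in $\Pi$ spans $B$ over $\Q$.
So if $t$ commensurates $\Pi$, it normalizes $B$.
By the Skolem--Noether theorem, $t = bz$ with $b \in B^{\times}$ and $z \in \Q_p^{\times}$.
Then $b$ commutes with $K$, so $b \in K^{\times}$.
\end{proof}

\begin{prop}\label{prop:key}
For some $n \geq n_0$, the element $\varepsilon_n$ is not a $p$-th power modulo some prime of $\Kac \cap K[p^n]$ above $\fl$.
\end{prop}

\begin{proof}
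Suppose the contrary.
For each $\sigma \in \GG_0$, choose an id\`ele $s$ with $[s] = \sigma$, and put $\fa_{\sigma} = s\fo$ and $t_{\sigma} = s_p$.
Consider the additive functions
\[
\Psi_{\sigma}(e) = \ind(\sigma u_{\fo}(e)) = f_{\fa_{\sigma}}(t_{\sigma}e),
\qquad
\Psi = \sum_{\sigma \in \GG_0} \Psi_{\sigma}.
\]
Our assumption gives $\Psi(te_n) = \ind([t]\varepsilon_n) = 0$ for all $t \in V^{\times}$ and $n \geq n_0$.

\smallskip
\emph{Step 1: $\Psi$ is invariant under $V^{\times}$.}
Let $\nu$ be the measure attached to $\Psi$.
Every iterated successor of $te_{n_0}$ is of the form $t'e_n$, so the restriction of $\nu$ to each $U_{te_{n_0}}$ is zero.
These sets cover the $V^{\times}$-orbit of the end $\Q_p \cdot 1 \in \mathbb{P}(V)$ of the half-line $(e_n)_n$.
If $V$ is a field, that orbit is all of $\mathbb{P}(V)$.
Otherwise its complement consists of two points fixed by $V^{\times}$, and $\nu$ is a combination of the Dirac measures at these points.
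In both cases,
\begin{equation}\label{eq:invariant}
\Psi(te) - \Psi(e) = 0 \qquad \text{for all $t \in V^{\times}$ and all edges $e$.}
\end{equation}

\smallskip
\emph{Step 2: separation of the summands.}
The map $\sigma \mapsto t_{\sigma}$ induces a homomorphism
\[
\GG_0 \to V^{\times}/K^{\times}\Q_p^{\times},
\]
independent of the choices.
Let $\GG_1$ be its kernel.
The target is uncountable, so we can fix $t \in V^{\times}$ whose class is not in the image.

For a coset $c = \sigma\GG_1$, put $\Psi_c = \sum_{\tau \in c} \Psi_{\tau}$.
By Lemma \ref{lem:lattice}, the function $\Psi_c$ is invariant under a group commensurable with $t_{\sigma}^{-1}\Pi t_{\sigma}$.
Likewise, $e \mapsto \Psi_c(te)$ is invariant under a group commensurable with $(t_{\sigma}t)^{-1} \Pi (t_{\sigma}t)$.
These $2[\GG_0 : \GG_1]$ groups are pairwise non-commensurable by Lemma \ref{lem:lattice}(2).
Applying Corollary \ref{cor:indep} to \eqref{eq:invariant}, we obtain
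\begin{equation}\label{eq:genus}
\sum_{\sigma \in \GG_1} \Psi_{\sigma} = 0.
\end{equation}

\smallskip
\emph{Step 3: the group $\GG_1$.}
By definition, $\GG_1$ consists of the torsion elements of $\GG$ which are represented by id\`eles with trivial $p$-component.
The class of such an id\`ele depends only on the fractional ideal $\fa$ of $\fo$ that it generates.
Since $K \cap \Q_p = \Q$ in $V$, this class is trivial if and only if $\fa$ is generated by a rational number.
Thus $\GG_1$ is the torsion subgroup of the group of fractional ideals of $\fo$ modulo rational ones.
A system of representatives is given by the $\fd^{-1}$, where $\fd$ runs over the squarefree products of the primes of $\fo$ ramified over $\Q$.
Therefore \eqref{eq:genus} reads $\sum_{\fd} f_{\fd^{-1}} = 0$.

If $\ell$ ramifies in $K$, the class of $\fl^{-1}$ is the arithmetic Frobenius at $\fl$.
Then $f_{\fl^{-1}\fa} = \ell f_{\fa} = f_{\fa}$, so $\fl$ only contributes a factor $2$ to the sum.
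Let $m$ be the product of the primes other than $p$ and $\ell$ which ramify in $K$, and write $m\fo = \fm^2$.
In all cases we get
\begin{equation}\label{eq:genus2}
\sum_{\fd \mid \fm} f_{\fd^{-1}} = 0.
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
To an edge $e = (x \subset y)$ we attach the triple
\[
A_x = \ol{E}_{\fo, x}, \qquad
C_x = \ker(A_x \to \ol{E}_{\fm^{-1}, x}), \qquad
P_e = \ker(A_x \to A_y).
\]
The value of the left hand side of \eqref{eq:genus2} at $e$ is $\Phi_m(A_x, C_x, P_e)$.
Every supersingular triple $(A, C, P)$ is isomorphic to one of these.
Indeed, Lemma \ref{lem:SA}(1) gives an isogeny $(A_{x_0}, C_{x_0}) \to (A, C)$ of $p$-power degree.
Its kernel is $x/x_0$ for a lattice $x \supset x_0$, so $(A, C) \simeq (A_x, C_x)$.
Then $P$ corresponds to $y/x$ for some lattice $y$.
Hence $\Phi_m = 0$, contrary to Proposition \ref{prop:nonzero}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:units}}

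Put $\Gamma^{\mathrm{ac}} = \Gal(\Kac/K)$.
Complex conjugation both fixes and inverts the Frobenius element of $\fl$ in $\Gamma^{\mathrm{ac}}$, so $\fl$ splits completely in $\Kac$.
Hence
\[
W_n = (\OO_{K_n}/\fl\OO_{K_n})^{\times} \otimes \F_p
\]
is free of rank one over $\F_p[\Gal(K_n/K)]$, and the norm maps are surjective.
The limit $W = \varprojlim_n W_n$ is free of rank one over the discrete valuation ring $\Omega(\Gamma^{\mathrm{ac}})$.

By Proposition \ref{prop:key}, the image $w \in W$ of $(\varepsilon_n)_n$ is nonzero.
Choose $\gamma \neq 1$ in $\Gamma^{\mathrm{ac}}$ which fixes each of the finitely many primes of $\Kac$ above $p$.
Then $(\varepsilon_n^{\gamma - 1})_n$ is a norm compatible system of global units, whose image $(\gamma - 1)w$ is still nonzero.
Every cokernel in Theorem \ref{thm:units} is a quotient of the finite group $W/\Omega(\Gamma^{\mathrm{ac}})(\gamma - 1)w$.
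This proves the theorem.
\qed

\section{Greenberg's generalized conjecture}\label{sec:GGC}

We combine Section \ref{sec:tame} with Theorem \ref{thm:units}.

\subsection{A single supersingular prime}

\begin{prop}\label{prop:single}
Let $F/K$ be a finite extension such that $X(F_{\infty})$ is finitely generated over $\Z_p$.
Let $\ell \neq p$ be a prime which does not split in $K$, and let $v$ be a prime of $F$ of residue degree one over $\fl$.
Then $X(\wt{F})$ and $X_{\{v\}}(\wt{F})$ are small.
\end{prop}

\begin{proof}
The module $X(\wt{F})$ is small by Proposition \ref{prop:ascent} with $N = F_{\infty}$.
Put $F' = F\Kac$ and $F_n = FK_n$.
Then $F'/F$ is a $\Z_p$-extension with finitely many primes above $p$, and $v$ splits completely in it.
By Proposition \ref{prop:oneprime}, it suffices to show that $X_{\{v\}}(F') = \varprojlim_n X_{\{v\}}(F_n)$ is finitely generated over $\Z_p$.
For this it is enough to bound the $p$-ranks of the groups $X_{\{v\}}(F_n)$.

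Class field theory gives exact sequences
\[
\OO_{F_n}^{\times} \to (\OO_{F_n}/v\OO_{F_n})^{\times} \otimes \Z_p \to X_{\{v\}}(F_n) \to X(F_n) \to 0.
\]
The cokernel of $X(F_{\infty}) \to X(F_n)$ is a quotient of $\Gal(F_{\infty}/F_n) \simeq \Z_p^2$, so the $p$-ranks of $X(F_n)$ are bounded.

The group $\Gal(F_n/F)$ injects into $\Gal(K_n/K)$, which acts freely on the primes above $\fl$.
Hence distinct primes of $F_n$ above $v$ lie over distinct primes of $K_n$, and the residue fields agree.
It follows that
\[
(\OO_{K_n}/\fl\OO_{K_n})^{\times} \to (\OO_{F_n}/v\OO_{F_n})^{\times}
\]
is surjective.
By Theorem \ref{thm:units}, the cokernel of the first map in the exact sequence has bounded $p$-rank.
This gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
By Proposition \ref{prop:single} for $F = K$, the module $X_{\{\fl\}}(K_{\infty})$ is small, that is, finitely generated over $\Z_p$.
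Apply Proposition \ref{prop:ascent} with $T = \{\fl\}$ and $N = K_{\infty}$.
\end{proof}

\subsection{Separation of Frobenius elements}

Fix an embedding $\ol{\Q} \hookrightarrow \C_p$.
We use the $p$-adic six exponentials theorem in the following form.

\begin{thm}[{Serre \cite{Ser66}}]\label{thm:six}
Consider a $2 \times 3$ matrix whose entries are $p$-adic logarithms of algebraic numbers which are $p$-adic units.
If its rows are linearly independent over $\Q$ and its columns are linearly independent over $\Q$, then it has rank two.
\end{thm}

For the rest of this section, let $M$ and $F = MK$ be as in Theorem \ref{thm:many}.
Note that $F$ is a CM field which is Galois over $\Q$.

\begin{prop}\label{prop:separate}
Let $v \neq v'$ be primes of $F$ above primes $\ell, \ell' \neq p$, and suppose that $\ell$ splits completely in $M$.
Then $\fq_v \neq \fq_{v'}$.
\end{prop}

\begin{proof}
For an ideal $\fa$ of $F$ prime to $p$, write $\fa^{h_F} = (\alpha)$ and put $\beta(\fa) = \alpha/\ol{\alpha}$.
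As $F$ is a CM field, $\beta(\fa)$ is well defined up to a root of unity.
By class field theory, the maps
\[
\fa \mapsto \log_p N\fa, \qquad \fa \mapsto \log_p \sigma\beta(\fa) \quad (\sigma \in \Gal(F/\Q))
\]
come from continuous homomorphisms $\Gal(\wt{F}/F) \to \C_p$.

Since $[M : \Q] \geq 4$, we can choose $\sigma$ whose restriction to $M$ is neither the identity nor complex conjugation.
Suppose that $\fq_v = \fq_{v'}$.
Then $\phi_v$ and $\phi_{v'}$ are proportional, so the matrix
\[
\begin{pmatrix}
\log_p Nv & \log_p \beta(v) & \log_p \sigma\beta(v) \\
\log_p Nv' & \log_p \beta(v') & \log_p \sigma\beta(v')
\end{pmatrix}
\]
has rank one.

The primes $v, \ol{v}, \sigma v, \sigma\ol{v}$ are distinct, because $\ell$ splits completely in $M$.
The divisors of $\beta(v)$ and $\sigma\beta(v)$ are $h_F(v - \ol{v})$ and $h_F(\sigma v - \sigma\ol{v})$, while that of $Nv$ is nonzero and invariant under complex conjugation.
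So these three numbers are multiplicatively independent, and the columns are linearly independent over $\Q$.
By Theorem \ref{thm:six}, the second row is a rational multiple of the first.

The first column now forces $\ell = \ell'$.
Then $Nv = Nv'$, so the two rows are equal.
By the second column, $\beta(v)/\beta(v')$ is a root of unity.
Thus $v - \ol{v} = v' - \ol{v'}$, which gives $v = v'$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:many}}

By Proposition \ref{prop:ascent}, it is enough to prove the following.

\begin{thm}\label{thm:small}
Let $T$ be a finite set of primes of $F$.
Assume either that we are in case (1) of Theorem \ref{thm:many} and $T$ lies above $\PP$, or that we are in case (2) and $T$ lies above $\PP \cup \PP'$.
Then $X_T(\wt{F})$ is small.
\end{thm}

\begin{proof}
In case (2) we have $X(F_{\infty}) = 0$ by Lemma \ref{lem:vanish}(1).
So $X(F_{\infty})$ is finitely generated over $\Z_p$ in both cases, and Proposition \ref{prop:ascent} settles the case $T = \emptyset$.

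Let $v \in T$ lie above $\ell$.
If $\ell \in \PP$, then $F_v = K_{\fl}$, so $X_{\{v\}}(\wt{F})$ is small by Proposition \ref{prop:single}.
Otherwise we are in case (2) and $\ell \in \PP'$.
As $F/\Q$ is Galois, some unit of $F$ is not a $p$-th power modulo $v$.
That unit generates the cyclic group $(\OO_F/v)^{\times} \otimes \Z_p$.
Since $p \nmid h_F$, we get $X_{\{v\}}(F) = 0$, and then $X_{\{v\}}(\wt{F}) = 0$ by Lemma \ref{lem:vanish}(1).

The theorem now follows from Propositions \ref{prop:manyprimes} and \ref{prop:separate}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cyc}]
Take $M = \Q(\mu_p)$.
Then $F = K(\mu_p)$ satisfies the hypothesis of Theorem \ref{thm:many}(2).
A prime $\ell \neq p$ which ramifies in a $p$-extension of $\Q$ satisfies $\ell \equiv 1 \pmod p$, so it splits completely in $M$.
If it does not split in $K$, it lies in $\PP$.
If it splits in $K$ and ramifies in $k$, then $\ell \not\equiv 1 \pmod{p^2}$ by assumption.
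In that case a primitive $p$-th root of unity is not a $p$-th power in $\F_{\ell}$, so $\ell \in \PP'$.
\end{proof}

\begin{rem}\label{rem:examples}
Let $p \equiv 3 \pmod 4$ and $K = \Q(\sqrt{-1})$, and let $M$ be the subfield of degree $2p$ of $\Q(\mu_{p^2})$.
The class numbers of $\Q(\sqrt{\pm p})$ are smaller than $p$.
So $K(\sqrt{-p})$ has class number prime to $p$, and it has only one prime above $p$.
By Lemma \ref{lem:vanish}(1), its first cyclotomic layer $F = MK$ has the same properties.
Hence Theorem \ref{thm:many}(2) applies to $F$.
\end{rem}

\section{Applications}\label{sec:app}

\subsection{Specialization to one variable}

\begin{cor}\label{cor:mu}
In the situation of Theorem \ref{thm:one}, the $p$-ranks of the class groups of the number fields between $L$ and $L_{\infty}$ are bounded.
Every $\Z_p$-extension of $L$ contained in $L_{\infty}$ has $\mu$-invariant zero, and the $\lambda$-invariants of these extensions are bounded.
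\end{cor}

\begin{proof}
For any intermediate field $L'$, the cokernel of $X(L_{\infty}) \to X(L')$ is a quotient of $\Gal(L_{\infty}/L')$.
Hence $X(L')$ needs at most two more generators over $\Z_p$ than $X(L_{\infty})$ does.
\end{proof}

\begin{rem}\label{rem:sharp}
(1) The modules in Theorem \ref{thm:one} can be large.
Suppose that $p$ is inert in $K$ and $p \nmid h_K$.
Take an inert prime $\ell \equiv -1 \pmod{p^a}$, and let $L/K$ be the subextension of degree $p^a$ of the ring class field of conductor $\ell$.
Then $p\OO_K$ splits completely in $L$.
So the inertia groups above $p$ in $\Gal(\wt{L}/L)$ have rank at most two, and they inject into $\Gal(L_{\infty}/L)$.
Thus $\wt{L}/L_{\infty}$ is unramified.
Since $\Gal(\wt{L}/L)$ has rank at least $p^a + 1$, the $\Z_p$-rank of $X(L_{\infty})$ is at least $p^a - 1$.

(2) The finite generation in Theorem \ref{thm:one} fails for two non-split primes, by the construction of Iwasawa \cite{Iwa73}.
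Let $\ell_1 \neq \ell_2$ be primes which are inert in $K$ and congruent to $1$ modulo $p$.
Let $k/\Q$ be cyclic of degree $p$ and conductor $\ell_1\ell_2$, and put $L = kK$.
At least $2p^n$ primes ramify in $LK_n/K_n$, while $K_n$ has unit rank $p^n - 1$.
By the ambiguous class number formula, $p^{p^n}$ divides the class number of $LK_n$.
Hence $L\Kac/L$ has positive $\mu$-invariant, and $X(L_{\infty})$ is not finitely generated over $\Z_p$.
Our method does not decide GGC for these fields.
\end{rem}

\subsection{$p$-adic Lie extensions and fine Selmer groups}

Let $(F, T)$ be either $(K, \{\fl\})$ as in Theorem \ref{thm:one}, or a pair as in Theorem \ref{thm:small}.
The second assertion below is Conjecture B of Coates--Sujatha \cite{CS05} for the extension $\LL/F$.

\begin{cor}\label{cor:Lie}
Let $\LL/F$ be a Galois extension which contains $\wt{F}$ and is unramified outside $T \cup S_p$.
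Suppose that $G = \Gal(\LL/F)$ is a torsion-free pro-$p$ $p$-adic Lie group.
Then $X(\LL)$ is pseudo-null over $\Lambda(G)$.
If $E/F$ is an elliptic curve with $F(E[p^{\infty}]) \subset \LL$, then the Pontryagin dual of the fine Selmer group of $E$ over $\LL$ is also pseudo-null.
\end{cor}

\begin{proof}
Take $N$ as in Proposition \ref{prop:ascent}(ii) and put $H = \Gal(\LL/N)$.
By Lemma \ref{lem:control}, $X(\LL)$ is finitely generated over $\Lambda(H)$.
So is the dual of the fine Selmer group, since that group embeds in $\Hom(X(\LL), E[p^{\infty}])$.

Choose $H \subset H' \subset G$ with $G/H' \simeq H'/H \simeq \Z_p$.
A $\Lambda(H')$-module which is finitely generated over $\Lambda(H)$ is torsion over $\Lambda(H')$.
By Venjakob \cite{Ven03}, a $\Lambda(G)$-module which is finitely generated and torsion over $\Lambda(H')$ is pseudo-null.
\end{proof}

\end{document}
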